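\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Singular sets in quasiconvex domains]{Sharp dimension of singular sets in quasiconvex Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
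\subjclass[2020]{35A02, 35B60, 35J15, 35P05.}

\begin{abstract}
We study solutions of elliptic equations with Lipschitz coefficients that vanish on an open part of the boundary of a quasiconvex Lipschitz domain in $\R^d$. We show that the critical points, together with the boundary points where the solution changes sign, form a set of Minkowski dimension at most $d-2$, with a bound polynomial in the doubling index. The dimension is optimal. It is new already for harmonic functions in $C^1$ domains, where the known bound on the boundary was $d-1-c$. The same argument propagates smallness from any set of dimension larger than $d-2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $u$ be a nontrivial harmonic function in a Lipschitz domain $\Omega\subset\R^d$ which vanishes on a relatively open part of $\partial\Omega$. Lin \cite{L91} asked whether $\nabla u$ can vanish there on a set of positive surface measure. For $C^{1,1}$ domains he proved much more, namely that this set has dimension at most $d-2$. This paper deals with two questions about the exponent $d-2$.

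The first is how far Lin's dimension bound survives when the boundary is rough. The theory was carried over to $C^{1,\alpha}$ and $C^1$-Dini domains by Adolfsson-Escauriaza \cite{AE97} and Kukavica-Nystr\"om \cite{KN98}. In $C^1$-Dini domains, Kenig-Zhao \cite{KZ22} proved that the singular set has finite $(d-2)$-dimensional measure; see Wang-Zhu \cite{WZ26} for equations with singular potentials. For convex domains, Lin's question was answered by Adolfsson-Escauriaza-Kenig \cite{AEK95}, and McCurdy \cite{M23} obtained codimension two estimates for critical sets of harmonic functions. All these proofs use that the frequency of $u$ stays bounded at small scales.

Without convexity or a Dini condition that bound is not available. Tolsa \cite{T23} nevertheless answered Lin's question in $C^1$ domains. In such domains the normal derivative may vanish for purely geometric reasons (see \cite{KZ23}), and the natural singular set on the boundary consists of the points at which zeros of $u$ accumulate. Near any other boundary point, $|u|$ is comparable to the Green function. Gallegos \cite{G23} proved that this set has Minkowski dimension at most $d-1-c$ for some small $c>0$, for operators with Lipschitz coefficients. Zhu-Zhuge \cite{ZZ23}, in their work on nodal sets of Dirichlet eigenfunctions, showed that $C^1$ and convex domains can be treated together within the quasiconvex domains of Jia-Li-Wang \cite{JLW10}. Cai \cite{Cai24} then extended the bound $d-1-c$ to that class. This leaves the following problem.

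{\em In a $C^1$ domain, or more generally in a quasiconvex Lipschitz domain, does the singular set of $u$ have dimension at most $d-2$ up to the boundary?}

The second question concerns propagation of smallness. For equations with Lipschitz coefficients, Logunov-Malinnikova \cite{LM18} showed that smallness of $|\nabla u|$ propagates from interior sets of dimension larger than $d-1-c$. They expected an affirmative answer to the following.

{\em Does smallness propagate from every set of dimension larger than $d-2$?}

Foster-Gallegos \cite{FG25} proved this for harmonic functions in the interior. We are not aware of a proof for Lipschitz coefficients, or of a version for subsets of a $C^1$ or convex boundary. For the size of interior critical sets we refer to Cheeger-Naber-Valtorta \cite{CNV15} and Naber-Valtorta \cite{NV17}, and to the recent preprint \cite{P26} for the sharp bound in the harmonic case.

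The two questions share one difficulty. Codimension two is usually reached by cone splitting, whose constants deteriorate as the frequency grows, while the arguments of \cite{L18,LM18}, which are uniform in the frequency, give only codimension $1+c$. We prove a codimension two statement that is uniform in the frequency and valid up to a quasiconvex boundary, and use it to answer both questions.

\subsection{Assumptions and main results}

Let $d\ge2$ and $\cL=-\nabla\cdot A\nabla$. Weak solutions of $\cL u=0$ are called $A$-harmonic. The real matrix $A$ is defined on $\R^d$ and satisfies the standard assumptions:
\begin{itemize}
\item Symmetry and ellipticity: $A^T=A$ and $\Lambda^{-1}I\le A\le\Lambda I$.
\item Lipschitz continuity: $|A(x)-A(y)|\le\gamma|x-y|$.
\end{itemize}
Near each boundary point, $\Omega$ coincides after a rigid motion with the region above a graph of Lipschitz constant at most $L$. The outward unit normal is denoted by $n$.

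\begin{definition}\label{def.qc}
A Lipschitz domain $\Omega$ is quasiconvex if there are $r_0>0$ and a nondecreasing function $\omega$ with $\omega(0+)=0$ such that
\begin{equation}\label{eq.qc}
(y-x)\cdot n(x)\le |y-x|\,\omega(|y-x|)
\end{equation}
for almost every $x\in\partial\Omega$ and every $y\in\Ob\cap B_{r_0}(x)$.
\end{definition}

The definition in \cite{ZZ23} asks that at each boundary point, in suitable coordinates centered there, the graph satisfy $\phi(x')\ge-|x'|\omega(|x'|)$. At a point with a tangent plane this forces $\nabla\phi(0)=0$, so it implies \eqref{eq.qc}. In particular, convex domains and bounded $C^1$ domains are quasiconvex.

Given an open set $V\subset\R^d$, we call $u\in H^1_{\rm loc}(V)$ a \emph{Dirichlet solution in $V$} if $u$ is $A$-harmonic in $\Omega\cap V$ and $u=0$ in $V\setminus\Omega$. Its nodal set is $Z(u)=\{x\in\Omega\cap V:u(x)=0\}$, and we put
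\begin{equation*}
\Sigma(u)=\{x\in\Omega\cap V:\nabla u(x)=0\}\cup\big(\overline{Z(u)}\cap\partial\Omega\cap V\big).
\end{equation*}
Thus $\Sigma(u)$ contains all interior critical points, whether or not $u$ vanishes there. In the theorems below, $V$ meets $\partial\Omega$, the set $\Omega\cap V$ is connected, and $F\subset V$ is compact.

Our main result is the following.

\begin{theorem}\label{thm.main}
Let $\Omega$ be a quasiconvex Lipschitz domain and let $A$ satisfy the standard assumptions. For every $\sigma\in(0,1)$ there is $\alpha=\alpha(d,L,\Lambda,\sigma)$ with the following property. If $u$ is a Dirichlet solution in $V$ and $0<\sup_V|u|\le2^N\sup_F|u|$ with $N\ge1$, then
\begin{equation}\label{eq.main}
\big|\{x\in\R^d:\dist(x,\Sigma(u)\cap F)<r\}\big|\le CN^\alpha r^{2-\sigma},\qquad 0<r<1,
\end{equation}
where $C$ depends only on $\sigma,A,\Omega,V$ and $F$. In particular, the upper Minkowski dimension of $\Sigma(u)\cap F$ is at most $d-2$.
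\end{theorem}

For eigenfunctions this gives a codimension two companion to the nodal estimate of \cite{ZZ23}.

\begin{theorem}\label{thm.eigen}
Assume in addition that $\Omega$ is bounded. Let $0\ne\varphi_\lambda\in H_0^1(\Omega)$ satisfy $\cL\varphi_\lambda=\lambda\varphi_\lambda$, and let
\[
S_\lambda=\{x\in\Omega:\varphi_\lambda(x)=|\nabla\varphi_\lambda(x)|=0\}\cup\big(\overline{Z(\varphi_\lambda)}\cap\partial\Omega\big).
\]
For every $\sigma\in(0,1)$ there are $\alpha=\alpha(d,L,\Lambda,\sigma)$ and $C=C(\sigma,A,\Omega)$ such that the $r$-neighborhood of $S_\lambda$ has volume at most $C\lambda^\alpha r^{2-\sigma}$ for $0<r<1$.
\end{theorem}

The next theorem answers the second question. Here $\cH^s_\infty$ is the $s$-dimensional Hausdorff content.

\begin{theorem}\label{thm.small}
Let $A$ satisfy the standard assumptions, let $\sigma\in(0,1)$, and let $E$ be a set with $\cH^{d-2+\sigma}_\infty(E)\ge m>0$.

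{\rm(i)} Let $\Omega$ be a quasiconvex Lipschitz domain and $E\subset F\cap\partial\Omega$. Fix a Dirichlet solution $G$ in $V$ which is positive in $\Omega\cap V$. Then every bounded Dirichlet solution $u$ in $V$ satisfies
\[
\sup_F|u|\le C\Big(\sup_{x\in E}\ \liminf_{\Omega\ni y\to x}\frac{|u(y)|}{G(y)}\Big)^{\vartheta}\Big(\sup_V|u|\Big)^{1-\vartheta}.
\]

{\rm(ii)} If $E\subset B_{1/2}$, then every $A$-harmonic function $u$ in $B_1$ with bounded gradient satisfies
\[
\sup_{B_{1/2}}|\nabla u|\le C\Big(\sup_E|\nabla u|\Big)^{\vartheta}\Big(\sup_{B_1}|\nabla u|\Big)^{1-\vartheta}.
\]

The constants $C$ and $\vartheta\in(0,1)$ are independent of $u$, and depend on $E$ only through $\sigma$ and $m$.
\end{theorem}

\begin{remark}
The function $x_1x_d$ shows that $d-2$ cannot be lowered in Theorem \ref{thm.main} or Theorem \ref{thm.small}. We do not prove \eqref{eq.main} with $\sigma=0$, and our exponent $\alpha$ is not explicit. For a fixed $\sigma$, the proofs use only that $\omega(0+)$ is smaller than a constant depending on $d,L,\Lambda,\sigma$. Hence, for domains with small Lipschitz constant $L$, the dimension is at most $d-2+o(1)$ as $L\to0$.
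\end{remark}

The proof is built on the scheme of Zhu-Zhuge \cite{ZZ23}, which develops that of Logunov-Malinnikova-Nadirashvili-Nazarov \cite{LMNN21}. At small scales a quasiconvex boundary is star-shaped about points slightly inside the domain, so the doubling index is almost monotone (shifted centers also appear in \cite{KN98,T23}). A large index then drops on some smaller ball, and a small index excludes zeros by a perturbation from a convex domain. To reach codimension two, we need the drop on every small ball away from a $(d-2)$-plane. This rests on two ingredients: (1) a comparison principle up to the boundary for the limit of $|u|^{1/N}$ as the doubling index $N$ tends to infinity; (2) a version of Logunov's simplex lemma \cite{L18} with $d$ vertices in place of $d+1$. With $d$ vertices, Logunov's covering argument misses a thin tube orthogonal to the simplex, and (1) shows that the solution cannot concentrate in that tube. For bounded $N$ we use cone splitting as in \cite{CNV15,M23}. The counting arguments are in the spirit of \cite{L18,LM18}.

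Section \ref{sec.blow} describes the blow-up limits of quasiconvex domains. Section \ref{sec.comp} contains the comparison principle and the almost monotonicity. The simplex lemma and the resulting covering estimate are in Section \ref{sec.drop}. Section \ref{sec.abs} treats small doubling indices and the passage from boundary balls to interior balls. The theorems are proved in Section \ref{sec.est}, and a Carleman estimate is proved in Appendix \ref{app}.

\section{Quasiconvex domains and their blow-up limits}\label{sec.blow}

\subsection{Normalization}

Up to the end of Section \ref{sec.abs} we work with the following local model. Constants there may depend on $d$ and $L$ without mention.

\begin{definition}
Let $0<\e\le\frac12$. The triple $(\Omega,A,u)$ is \emph{$\e$-admissible} in a ball $B$ of radius $R$ if
\begin{itemize}
\item $\Omega=\{x_d>\phi(x')\}$, where $\phi$ is $L$-Lipschitz on $\R^{d-1}$;
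\item $(y-x)\cdot n(x)\le\e|y-x|$ for a.e. $x\in\partial\Omega\cap B$ and all $y\in\Ob\cap B$;
\item $A$ is symmetric and Lipschitz, with $|A-I|+R|\nabla A|\le\e$ in $B$;
\item $u$ is a Dirichlet solution in $B$.
\end{itemize}
We then also say that $u$ is $\e$-admissible in $B$.
\end{definition}

\textbf{Fact 1:} Admissibility is preserved under translations, dilations and restriction to smaller balls. If $B\subset\Omega$, it is also preserved when a constant is subtracted from $u$.

\textbf{Fact 2:} In the setting of Theorem \ref{thm.main}, let $x_0\in\Ob\cap V$ and $\e>0$. For $r$ small, independently of $u$, the substitution $x=x_0+rA(x_0)^{1/2}\tilde x$ followed by a rotation makes $u$ $\e$-admissible in $B_4$, with a new constant $L$ depending only on the old one and $\Lambda$. Indeed, a Lipschitz epigraph is an open set invariant under addition of an open cone, and this property is stable under linear maps. The substitution multiplies the factor $\omega(|y-x|)$ in \eqref{eq.qc} by at most $\Lambda$. We call these coordinates a \emph{chart} at $x_0$. We always take $r$ so small that $\overline{B_4}$ corresponds to a subset of $V$, and to a subset of $\Omega\cap V$ if $x_0\in\Omega$.

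If $u$ is admissible in $B$, then $|u|$ is a subsolution in $B$. The Caccioppoli and De Giorgi-Nash estimates give, for some $\kappa_0>0$,
\begin{equation}\label{eq.local}
\norm{u}_{C^{\kappa_0}(B_s(x))}+\norm{\nabla u}_{L^2(B_s(x))}\le C(s,r)\norm{u}_{L^2(B_r(x))}
\end{equation}
whenever $s<r$ and $B_r(x)\subset B$. For $x\in\Ob$, define the mean of $u$ and its truncated doubling index by
\[
h_u(x,r)=\Big(\frac1{|B_r|}\int_{B_r(x)}u^2\Big)^{1/2},\qquad
N_u(x,r)=\max\Big\{1,\ \log_2\frac{h_u(x,2r)}{h_u(x,r)}\Big\},
\]
with $N_u(x,r)=\infty$ if $h_u(x,r)=0$.

We will also use the interior three-ball inequality for Lipschitz coefficients and its standard consequence \cite{GL86,ARRV09}. If $W$ is a connected open set, $W'\subset W$ is compact and $s>0$, then there are $C$ and $\vartheta>0$ such that
\begin{equation}\label{eq.chain}
\sup_{W'}|v|\le C\big(\sup_{B'}|v|\big)^\vartheta\big(\sup_W|v|\big)^{1-\vartheta}
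\end{equation}
for all bounded $A$-harmonic $v$ in $W$ and all balls $B'\subset W'$ of radius $s$.

\subsection{Convex limits}

A \emph{blow-up sequence} is a sequence $(\Omega_j,A_j,u_j)$ of $\e_j$-admissible triples in $B_{R_j}$, where $\e_j\to0$, $R_j\to R\in[2,\infty]$, and $\overline{\Omega_j}$ meets $\overline{B_1}$. We always pass to a subsequence along which the functions $\phi_j$ converge locally uniformly, possibly to $-\infty$. Let $D$ be the limiting open epigraph, possibly $\R^d$, and put $K=\overline D\cap B_R$. A unit vector $\nu$ \emph{supports} $K$ at $x\in\partial D\cap B_R$ if $(y-x)\cdot\nu\le0$ for all $y\in K$.

Let $Y\subset B_R$ be compact and $a\in\R^d$. We say that $K$ is \emph{strictly star-shaped about $a$ on $Y$} if
\begin{equation}\label{eq.star}
(x-a)\cdot\nu>0\quad\text{whenever $x\in\partial D\cap Y$ and $\nu$ supports $K$ at $x$.}
\end{equation}
This always holds when $a\in D\cap B_R$, since $a$ is then an interior point of $K$.

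\begin{lemma}\label{lem.geom}
{\rm(i)} If \eqref{eq.star} holds, then there is $\kappa>0$ such that, for all large $j$, $(x-a)\cdot n_j(x)\ge\kappa$ for a.e. $x\in\partial\Omega_j\cap Y$.

{\rm(ii)} The set $K$ is convex.
\end{lemma}

\begin{proof}
If (i) fails, there are points $x_j\in\partial\Omega_j\cap Y$ at which the admissibility inequality holds and such that, along a subsequence, $x_j\to x\in\partial D\cap Y$, $n_j(x_j)\to\nu$ and $(x-a)\cdot\nu\le0$. Every $y\in K$ is a limit of points of $\overline{\Omega_j}$. Hence $\nu$ supports $K$ at $x$, contrary to \eqref{eq.star}.

For (ii), take $a,b\in D\cap B_{R'}$ with $R'<R''<R$. Apply (i) with $Y=\overline{B_{R''}}$, and assume $\kappa<R''-R'$. Put $f_j(x)=x_d-\phi_j(x')$ and $\hat x=x-f_j(x)e_d\in\partial\Omega_j$. For a.e. $x\in B_{R'}$ with $|f_j(x)|<\kappa$,
\[
(a-x)\cdot\nabla f_j(x)=|\nabla f_j(x)|\,(\hat x-a)\cdot n_j(\hat x)-f_j(x)>0 .
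\]
Within this strip, $f_j$ is therefore nondecreasing along segments directed towards $a$. Since $f_j(b)>0$ for large $j$, the segment $[b,a]$ lies in $\Omega_j$, and in the limit it lies in $K$. As $D\cap B_R$ is dense in $K$, (ii) follows.
\end{proof}

\begin{lemma}\label{lem.limit}
Suppose that a blow-up sequence is bounded in $L^2_{\rm loc}(B_R)$. Then a subsequence converges locally uniformly in $B_R$, and in $C^1_{\rm loc}(D\cap B_R)$, to a function $u\in H^1_{\rm loc}(B_R)$ which is harmonic in $D\cap B_R$ and zero elsewhere.

If $u\not\equiv0$ and $x\in K$, then $\log h_u(x,r)$ is a finite convex function of $\log r$ for $0<r<R-|x|$. If it is affine with slope $N$ on some interval, then $(y-x)\cdot\nabla u(y)=Nu(y)$ in $D\cap B_R$.
\end{lemma}

\begin{proof}
The convergence follows from \eqref{eq.local} and interior Schauder estimates. The set $D\cap B_R$ is convex, hence connected. By the maximum principle and analyticity, the mean $H(r)$ of $u^2$ over $\partial B_r(x)$ is therefore positive. The frequency
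\[
\mathcal N(r)=\frac{rH'(r)}{2H(r)}=\frac{r\int_{B_r(x)}|\nabla u|^2}{\int_{\partial B_r(x)}u^2}
\]
satisfies Almgren's inequality for star-shaped Lipschitz domains \cite{AEK95,T23,ZZ23},
\[
\mathcal N'(r)\ge\frac{2\int_{\partial B_r(x)}\big((y-x)\cdot\nabla u-\mathcal N(r)u\big)^2}{r\int_{\partial B_r(x)}u^2}.
\]
So $\log H$ is convex in $\log r$. By H\"older's inequality, the same holds for the logarithm of $h_u(x,r)^2=d\int_0^1H(sr)s^{d-1}ds$. If $h_u(x,r)=cr^N$ on an interval, differentiation gives $H(r)=c'r^{2N}$ there. Then $\mathcal N=N$ on that interval, and $(y-x)\cdot\nabla u=Nu$ in an annulus centered at $x$. This annulus meets $D$, and the identity extends by analyticity.
\end{proof}

\section{Comparison principle and almost monotonicity}\label{sec.comp}

When the doubling indices of a blow-up sequence tend to infinity, Lemma \ref{lem.limit} gives no information. In this section we find a substitute for it.

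\subsection{A Carleman estimate}

Let $U$ be a bounded open set and $a\notin\overline U$. By a \emph{radial barrier} on $U$ with pole $a$ we mean a function $\Phi(x)=g(\rho)$, $\rho=|x-a|$, where $g$ is smooth and
\begin{equation}\label{eq.barrier}
g'(\rho)>0,\qquad g''(\rho)+\rho^{-1}g'(\rho)<0\qquad\text{for all }x\in\overline U.
\end{equation}
These are the classical radial Carleman weights; see \cite[Section 17.2]{H85}. The version for Lipschitz boundaries that we need is proved in Appendix \ref{app}.

\begin{proposition}\label{prop.carleman}
Let $\Phi$ be a radial barrier on $U$. There are $\gamma_0,\tau_0,C>0$ such that the following holds. Let $\Omega$ be a Lipschitz epigraph and let $A$ be symmetric with $|A-I|+|\nabla A|\le\gamma_0$ in $U$. Assume that $n\cdot A\nabla\Phi\ge\kappa$ a.e. on $\partial\Omega\cap U$ for some $\kappa>0$. If $w\in H_0^1(\Omega)$ has compact support in $U$ and $\cL w\in L^2(\Omega)$, then
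\[
\tau^{3/2}\norm{e^{-\tau\Phi}w}_{L^2(\Omega)}\le C\norm{e^{-\tau\Phi}\cL w}_{L^2(\Omega)}\qquad\text{for }\tau\ge\tau_0 .
\]
\end{proposition}

\subsection{The growth profile}

Given a blow-up sequence and numbers $T_j\to\infty$, define the \emph{growth profile}
\[
\Psi(x)=\limsup_{j\to\infty,\ y\to x}|u_j(y)|^{1/T_j},\qquad x\in B_R .
\]
It is upper semicontinuous and vanishes outside $K$. In our applications it will be locally bounded. Write $M(x,r)$ for the maximum of $\Psi$ on $\overline{B_r(x)}\subset B_R$. If $x_j\to x$ and $s<r$, then \eqref{eq.local} gives
\begin{equation}\label{eq.hM}
M(x,s)\le\limsup_{j\to\infty}h_{u_j}(x_j,r)^{1/T_j}\le M(x,r).
\end{equation}

\begin{lemma}[Comparison principle]\label{lem.comparison}
Let $\Phi$ be a radial barrier on $U\Subset B_R$ with pole $a$, and let $K$ be strictly star-shaped about $a$ on $\overline U$. If $\Psi<e^\Phi$ on $\partial U$, then $\Psi<e^\Phi$ in $U$.
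\end{lemma}

\begin{proof}
By compactness of $\partial U$, there are $s>0$ and an open neighborhood $W$ of $\partial U$ such that $|u_j|\le e^{T_j(\Phi-2s)}$ in $W$ for large $j$. Take $\chi\in C_c^\infty(U)$ equal to $1$ near the compact set $U\setminus W$. Cover $\supp\nabla\chi$ by finitely many balls whose doubles lie in $W$, and so small that $\Phi$ oscillates by at most $s$ on each double. By \eqref{eq.local},
\[
\norm{e^{-T_j\Phi}\,\nabla\cdot A_j\nabla(\chi u_j)}_{L^2(\Omega_j)}\le Ce^{-sT_j}.
\]
By Lemma \ref{lem.geom} and $A_j\to I$, Proposition \ref{prop.carleman} applies to $\chi u_j$ with $\tau=T_j$ for large $j$. Thus $\norm{e^{-T_j\Phi}\chi u_j}_{L^2}\le Ce^{-sT_j}$. Using \eqref{eq.local} on arbitrarily small balls, we get $\Psi\le e^{\Phi-s}$ on $U\setminus W$. On $U\cap W$ this holds by the choice of $W$.
\end{proof}

Moving the pole slightly into the domain gives a three-ball inequality at every point of $K$.

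\begin{lemma}\label{lem.three}
Suppose $\Psi$ is locally bounded. Let $x\in K$, $0<r_1<r_3<R-|x|$, and $r_2=r_1^{1-s}r_3^{s}$ with $0<s<1$. Then $M(x,r_2)\le M(x,r_1)^{1-s}M(x,r_3)^s$.
\end{lemma}

\begin{proof}
Take $b_1>M(x,r_1)$ and $b_3>\max\{b_1,M(x,r_3)\}$. Choose $b,p>0$ with $br_1^p=b_1$ and $br_3^p=b_3$. For small $t>0$, the function
\[
g(\rho)=\log b+p\log\rho-t(\log\rho)^2
\]
satisfies \eqref{eq.barrier} on $[r_1,r_3]$. If $t$ is small and $a\in D\cap B_R$ is close to $x$, upper semicontinuity gives $M(a,r_i)<e^{g(r_i)}$ for $i=1,3$. Lemma \ref{lem.comparison} on the annulus $r_1<|y-a|<r_3$ then yields $M(x,r_2)\le e^{g(r_2+|a-x|)}$. Letting $a\to x$ and $t\to0$, we obtain $M(x,r_2)\le b_1^{1-s}b_3^s$. It remains to let $b_i$ decrease to $M(x,r_i)$.
\end{proof}

\subsection{Almost monotonicity}

The next lemma is the almost monotonicity of \cite{ZZ23}, stated for our doubling index. We include a short proof.

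\begin{lemma}\label{lem.mono}
For every $\eta>0$ there is $\e>0$ such that, if $x\in\Ob$ and $u$ is $\e$-admissible in $B_{4r}(x)$, then
\[
N_u(x,r)\le(1+\eta)N_u(x,2r).
\]
\end{lemma}

\begin{proof}
Otherwise there is a blow-up sequence in $B_4$, with $0\in\overline{\Omega_j}$ and $T_j=N_{u_j}(0,2)\in[1,\infty)$, such that
\[
h_{u_j}(0,1)\le2^{-(1+\eta)T_j},\qquad h_{u_j}(0,2)=1,\qquad h_{u_j}(0,4)\le2^{T_j}.
\]
If $T_j\to T<\infty$ along a subsequence, the limit in Lemma \ref{lem.limit} satisfies $1=h_u(0,2)^2\le h_u(0,1)h_u(0,4)\le2^{-\eta T}$, which is false. If $T_j\to\infty$, then by \eqref{eq.hM} we have $M(0,r)\le2^{-1-\eta}$ for $r<1$, $M(0,r)\le2$ for $r<4$, and $M(0,2)\ge1$. This contradicts Lemma \ref{lem.three}.
\end{proof}

From now on $\e$ is always so small that Lemma \ref{lem.mono} holds with $\eta=1$.

\section{Drop of doubling index off codimension two}\label{sec.drop}

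To detect critical points at which $u\ne0$, we have to subtract constants in interior balls. Let $\cT$ be either $\{0\}$ or $\R$. \emph{The choice $\cT=\R$ is allowed only when the ball of admissibility is contained in $\Omega$.} Define
\[
N_\cT(x,r)=\sup_{t\in\cT}N_{u-t}(x,r),\qquad N^*_\cT(x,r)=\sup_{y\in\Ob\cap B_{2r}(x)}N_\cT(y,r).
\]
By Fact 1, Lemma \ref{lem.mono} also holds for $N_\cT$.

\subsection{A simplex lemma with $d$ vertices}

The following lemma is the central step of the paper. Its constants do not depend on $N$.

\begin{lemma}\label{lem.simplex}
For $\theta,w\in(0,1)$ there are $k\in\mathbb N$ and $\eta,\e\in(0,\frac12)$ with the following property. Let $u$ be $\e$-admissible in $B_{2^{k+2}}$, let $N\ge1+\theta$, and assume that
\begin{equation}\label{eq.upperN}
N_\cT(x,2^i)\le N\qquad\text{for all }x\in\Ob\cap B_2\text{ and }i=0,\dots,k.
\end{equation}
Then the set $\{x\in\Ob\cap\overline{B_1}:N_\cT(x,1)\ge(1-\eta)N\}$ lies within distance $w$ of an affine plane of dimension $d-2$.
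\end{lemma}

\begin{proof}
Suppose not. We obtain a blow-up sequence with $R=\infty$, parameters $k_j\to\infty$ and $\eta_j\to0$, and numbers $N_j\ge1+\theta$, for which the conclusion fails. We may assume that $\cT$ does not depend on $j$. In the $j$-th exceptional set choose successively $x_j^1,\dots,x_j^d$, each at distance more than $w$ from the affine span of its predecessors. Along a subsequence these points converge to affinely independent points $x^1,\dots,x^d\in K\cap\overline{B_1}$.

Choose $t_j^m\in\cT$ so that $v_j^m=u_j-t_j^m$ satisfies $N_{v_j^m}(x_j^m,1)\ge(1-2\eta_j)N_j$. By Lemma \ref{lem.mono}, \eqref{eq.upperN} and $N_j\ge1+\theta$, for each fixed $i\ge0$ we have
\begin{equation}\label{eq.pinch}
(1-o(1))N_j\le\log_2\frac{h_{v_j^m}(x_j^m,2^{i+1})}{h_{v_j^m}(x_j^m,2^i)}\le N_j .
\end{equation}
After relabeling, multiplying by a constant and subtracting $t_j^1$, we may assume that
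\begin{equation}\label{eq.normal}
v_j^1=u_j,\qquad h_{v_j^m}(x_j^m,1)\le h_{u_j}(x_j^1,1)=1\quad\text{for all }m.
\end{equation}
Since $t_j^m=v_j^1-v_j^m$ and $B_1\subset B_2(x_j^m)$ for every $m$, it follows that
\begin{equation}\label{eq.const}
|t_j^m|\le C2^{N_j}.
\end{equation}

\emph{Case 1: $N_j\to N<\infty$ along a subsequence.} By Lemma \ref{lem.limit}, we may assume $u_j\to u$ and $t_j^m\to t^m$. Since $N_u(x^1,1)=N>1$, the function $u$ is not constant, so $u-t^m\not\equiv0$. By \eqref{eq.pinch}, the convex function $\log_2r\mapsto\log_2h_{u-t^m}(x^m,r)$ increases by exactly $N$ on each interval $[i,i+1]$, $i\ge0$. It is therefore affine there, and
\[
(y-x^m)\cdot\nabla u=N(u-t^m)\quad\text{in }D,\qquad m=1,\dots,d.
\]
Subtracting these identities shows that $(x^m-x^1)\cdot\nabla u$ is constant in $D$. Thus $\nabla^2u$ has rank at most one, and being trace free it vanishes. Differentiating the first identity now gives $\nabla u=N\nabla u$. Hence $\nabla u=0$ and then $u=0$, a contradiction.

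\emph{Case 2: $N_j\to\infty$.} Let $\Psi$ and $\Psi^m$ be the growth profiles of $u_j$ and $v_j^m$ with $T_j=N_j$. The function $M$ refers to $\Psi$.

\emph{Step 1: upper bounds from the vertices.} By \eqref{eq.pinch}, \eqref{eq.normal} and \eqref{eq.hM}, we have $\Psi^m\le2^i$ in $B_{2^i}(x^m)$ for all $i\ge0$. Lemma \ref{lem.three} improves this to $\Psi^m(y)\le|y-x^m|$ for $|y-x^m|\ge1$. By \eqref{eq.const}, $\Psi\le\max\{\Psi^m,2\}$. Consequently
\begin{equation}\label{eq.vertex}
\Psi(y)\le|y-x^m|\qquad\text{if }|y-x^m|\ge2,\quad m=1,\dots,d.
\end{equation}

\emph{Step 2: a lower bound at the barycenter.} By \eqref{eq.pinch}, \eqref{eq.normal}, \eqref{eq.hM} and Step 1, $M(x^1,2^i)=2^i$ for all $i\ge0$. Lemma \ref{lem.three} then gives $M(x^1,r)=r$ for all $r\ge1$.

Let $\bar x$ be the barycenter of $x^1,\dots,x^d$. It belongs to $K$ by convexity, so there are $\bar x_j\in\overline{\Omega_j}\cap B_2$ converging to $\bar x$. Let $l>i\ge1$. By \eqref{eq.upperN},
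\[
h_{u_j}(\bar x_j,2^i)\ge2^{-(l-i)N_j}h_{u_j}(\bar x_j,2^l)
\]
for large $j$. Using \eqref{eq.hM} and $|\bar x-x^1|\le2$, we find
\[
M(\bar x,2^i)\ge2^{i-l}M(\bar x,2^l-1)\ge2^{i-l}M(x^1,2^l-3)=2^i(1-3\cdot2^{-l}).
\]
Letting $l\to\infty$ gives
\begin{equation}\label{eq.center}
M(\bar x,2^i)\ge2^i\qquad\text{for all }i\ge1.
\end{equation}

\emph{Step 3: concentration in a tube.} Take new orthonormal coordinates $y=(y',z)\in\R^{d-1}\times\R$ in which $\bar x=0$ and all $x^m$ lie in $\{z=0\}$. Then $|x^m|\le2$, and the simplex with vertices $x^m$ contains a disc $\{|y'|\le b,\ z=0\}$ with $b>0$. For each $y$, some vertex satisfies $x^m\cdot y\ge b|y'|$. So \eqref{eq.vertex} implies
\begin{equation}\label{eq.ridge}
\Psi(y)^2\le|y|^2-2b|y'|+4\qquad\text{for }|y|\ge4.
\end{equation}
By \eqref{eq.center} there are points $y_i=(y_i',z_i)\in K$ with $\Psi(y_i)\ge2^i\ge|y_i|$. They tend to infinity because $\Psi$ is locally bounded, and \eqref{eq.ridge} forces $|y_i'|\le2/b$ for large $i$. Passing to a subsequence and reversing the $z$-axis if necessary, we assume $z_i\to+\infty$. Since $K$ is closed and convex, it then contains the half-cylinder
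\begin{equation}\label{eq.cyl}
\{|y'|\le b,\ z\ge0\}.
\end{equation}

\emph{Step 4: a barrier in the tube.} Let $a=(0,-1)$, $\rho=|y-a|$, and $\rho_0=|y_i-a|$ with $i$ large. Define
\[
U=\Big\{|y'|<\frac4b,\ z>0,\ |\rho-\rho_0|<\frac{\rho_0}2\Big\},\qquad
\Phi=g(\rho)=\log(\rho-1)+\frac{(\rho-\rho_0)^2}{20\rho_0^3}.
\]
For large $\rho_0$, on $\overline U$ we have $z\ge\rho_0/4$, $g'>0$ and
\[
g''+\frac{g'}\rho=-\frac1{\rho(\rho-1)^2}+\frac1{10\rho_0^3}\Big(2-\frac{\rho_0}\rho\Big)\le\Big(-\frac8{27}+\frac2{15}\Big)\rho_0^{-3}<0.
\]
So $\Phi$ is a radial barrier on $U$.

The pole $a$ need not belong to $K$, so we must check \eqref{eq.star}. Let $\nu=(\nu',\nu_z)$ support $K$ at $y\in\partial D\cap\overline U$. By \eqref{eq.cyl}, $\nu_z\le0$ and $y\cdot\nu\ge b|\nu'|$. Hence $z|\nu_z|\le y'\cdot\nu'\le4/b$, and so $|\nu_z|\le16/(b\rho_0)$. For large $\rho_0$ we conclude that
\[
(y-a)\cdot\nu\ge b|\nu'|-|\nu_z|>0.
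\]

Next we compare $\Psi$ and $e^\Phi$. The identity
\[
(\rho-1)^2=|y|^2-\frac{2|y'|^2}{\rho+z+1}
\]
shows that $|y|^2-1\le(\rho-1)^2\le|y|^2$ on $\overline U$ for large $\rho_0$. On the lateral part $|y'|=4/b$ of $\partial U$, \eqref{eq.ridge} gives
\[
\Psi^2\le|y|^2-4<(\rho-1)^2\le e^{2\Phi}.
\]
On the two ends $|\rho-\rho_0|=\rho_0/2$ it gives, for large $\rho_0$,
\[
\Psi^2\le(\rho-1)^2+5<(\rho-1)^2\Big(1+\frac1{40\rho_0}\Big)\le e^{2\Phi}.
\]
By Lemma \ref{lem.comparison}, $\Psi<e^\Phi$ in $U$. However, $y_i\in U$ and
\[
\Psi(y_i)\ge|y_i|\ge\rho_0-1=e^{\Phi(y_i)}.
\]
This contradiction proves the lemma.
\end{proof}

\subsection{A covering estimate}

A number is called dyadic if it is an integer power of $2$.

\begin{lemma}\label{lem.drop}
For $\theta,\sigma\in(0,1)$ there are a dyadic $\delta\le\frac18$, $\alpha\ge1$ and $\e>0$ with the following property. Let $u$ be $\e$-admissible in $B_4$, and let $N^*_\cT(0,1)\le N$ with $N\ge1+\theta$. Then every $\delta$-separated set $X\subset\Ob\cap B_1$ satisfies
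\[
\sum_{x\in X}N^*_\cT(x,\delta)^\alpha\le\delta^{-(d-2+\sigma)}N^\alpha .
\]
\end{lemma}

\begin{proof}
A subset of the unit ball lying within distance $w$ of a $(d-2)$-plane can be covered by $Cw^{-(d-2)}$ balls of radius $w$ centered in that subset. Fix a dyadic $w$ so small that this number is at most $w^{-(d-2+\sigma/2)}$. Let $k$ and $\eta$ be given by Lemma \ref{lem.simplex}. Put $\delta=2^{-k-3}w^p$, where the integer $p$ will be chosen below, and let $\eta'\in(0,\eta/8)$. We take $\e$ so small that Lemma \ref{lem.simplex} applies and, by Lemma \ref{lem.mono},
\begin{equation}\label{eq.block}
N_\cT(y,s)\le(1+\eta')N_\cT(y,s')
\end{equation}
for $y\in\Ob\cap B_2$ and dyadic $\delta\le s\le s'\le1$. In particular, all these indices are at most $N'=(1+\eta')N$.

Let $Y=\{y\in\Ob\cap B_{3/2}:N_\cT(y,\delta)>(1-\eta/2)N\}$. By \eqref{eq.block}, $N_\cT(y,s)\ge(1-\eta)N'$ for $y\in Y$ and dyadic $s\in[\delta,1]$. For $y\in Y$ and dyadic $s\in[\delta,2^{-k-3}]$, Lemma \ref{lem.simplex}, rescaled and applied with $N'$, shows that $Y\cap B_s(y)$ lies within distance $ws$ of a $(d-2)$-plane. Start from a cover of $Y$ by $C2^{kd}$ balls of radius $2^{-k-3}$ centered in $Y$, and refine it $p$ times. We obtain a cover of $Y$ by at most $C2^{kd}\delta^{-(d-2+\sigma/2)}$ balls of radius $\delta$.

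If $x\in X$ and $N^*_\cT(x,\delta)>(1-\eta/2)N$, then $B_{2\delta}(x)$ meets $Y$. We can therefore fix $p$, independently of $\eta'$, so that the number of such $x$ is at most $\frac14\delta^{-(d-2+\sigma)}$. Since $X$ has at most $C\delta^{-d}$ elements,
\[
\sum_{x\in X}N^*_\cT(x,\delta)^\alpha\le\Big(C\delta^{-d}(1-\eta/2)^\alpha+\tfrac14\delta^{-(d-2+\sigma)}(1+\eta')^\alpha\Big)N^\alpha .
\]
Choose $\alpha$ so that the first term in the parentheses is at most $\frac12$. Then choose $\eta'$ with $(1+\eta')^\alpha\le2$, and finally choose $\e$.
\end{proof}

\begin{proposition}\label{prop.cover}
Under the hypotheses of Lemma \ref{lem.drop}, for every integer $k\ge0$ and every $\mu>0$ the set
\[
E_k(\mu)=\big\{x\in\Ob\cap B_1:\ N_\cT(x,\delta^i)>1+\theta\text{ for }0\le i\le k,\ \ N_\cT(x,\delta^k)\ge\mu\big\}
\]
can be covered by at most $(N/\mu)^\alpha\delta^{-k(d-2+\sigma)}$ balls of radius $\delta^k$.
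\end{proposition}

\begin{proof}
We construct generations of balls, each of which covers $E_k(\mu)$. Generation zero is $B_1$, with weight $N^\alpha$. Given a ball $B_{\delta^i}(x)$ of generation $i<k$, choose a maximal $\delta^{i+1}$-separated subset of $E_k(\mu)\cap B_{\delta^i}(x)$. Its points $y$ are the centers of the children $B_{\delta^{i+1}}(y)$, and each child receives the weight $N^*_\cT(y,\delta^{i+1})^\alpha$.

Here $B_{4\delta^{i+1}}(y)\subset B_{4\delta^i}(x)$, and $N^*_\cT(y,\delta^{i+1})>1+\theta$ because $y\in E_k(\mu)$. Hence Lemma \ref{lem.drop} applies at each step, and generation $k$ has total weight at most $N^\alpha\delta^{-k(d-2+\sigma)}$. If $E_k(\mu)$ is nonempty, each ball of that generation has weight at least $\mu^\alpha$.
\end{proof}

\section{Absence of singular points}\label{sec.abs}

We first show that a doubling index close to $1$ rules out points of $\Sigma(u)$.

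\begin{lemma}\label{lem.int}
There are $c,\e>0$ such that, if $u$ is $\e$-admissible in $B_2\subset\Omega$, $u(0)=0$ and $N_u(0,1)\le\frac32$, then $|\nabla u(0)|\ge c\,h_u(0,1)>0$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem.limit} produces a harmonic function in $B_2$ with $u(0)=|\nabla u(0)|=0$, $h_u(0,1)=1$ and $h_u(0,2)\le2^{3/2}$. Expansion in spherical harmonics gives $h_u(0,2)\ge4$.
\end{proof}

At the boundary we use the Carleson estimate and the boundary Harnack principle \cite{CFMS81}. There is $c_1\in(0,1)$ such that, if $0\in\partial\Omega$ and $p,q$ are nonnegative Dirichlet solutions in $B_1$ with $p(c_1e_d)>0$, then
\begin{equation}\label{eq.BHP}
q\le Cq(c_1e_d)\quad\text{and}\quad\frac qp\le C\,\frac{q(c_1e_d)}{p(c_1e_d)}\qquad\text{in }\Omega\cap B_{c_1}.
\end{equation}
The first half of the next proof is a compactness form of the boundary perturbation argument in \cite[Section 5]{ZZ23}.

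\begin{lemma}\label{lem.bdry}
There are $\theta,c_0,\e\in(0,\frac12)$ with the following property. If $u$ is $\e$-admissible in $B_2$, $0\in\partial\Omega$ and $N_u(0,1)\le1+\theta$, then one of $\pm u$ is positive in $\Omega\cap B_{c_0}$, and $\Sigma(u)\cap B_{c_0}=\varnothing$.
\end{lemma}

\begin{proof}
To prove the sign property in $B_{c_1}$, it suffices to verify it along a subsequence of any blow-up sequence in $B_2$ with $0\in\partial\Omega_j$, $h_{u_j}(0,1)=1$ and $N_{u_j}(0,1)\to1$. Let $u$ be the limit from Lemma \ref{lem.limit}. By convexity, $K\subset\{y\cdot e\ge0\}$ for some unit vector $e$. The subharmonic function $|u|$ vanishes on $\{y\cdot e\le0\}$, so $|u(y)|\le C|y|$ near $0$. Hence every slope of the convex function $\log r\mapsto\log h_u(0,r)$ is at least $1$. Since $h_u(0,2)\le2h_u(0,1)$, all slopes equal $1$.

By Lemma \ref{lem.limit}, $u$ is homogeneous of degree one, and $\int_{B_1}|\nabla u|^2=\int_{\partial B_1}u^2$. Its restriction to $\partial B_1$ is therefore supported in a hemisphere and has Rayleigh quotient $d-1$, which is the first Dirichlet eigenvalue of the hemisphere. After a change of sign, $u=b\,(y\cdot e)_+$ with $b>0$.

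Write $u_j=p_j-q_j$ in $\Omega_j\cap B_1$, where $p_j$ and $q_j$ are $A_j$-harmonic with boundary values $(u_j)_+$ and $(u_j)_-$. Then $q_j\to0$ uniformly, while $p_j(c_1e_d)\to u(c_1e_d)>0$ because $c_1e_d\in D$. By \eqref{eq.BHP}, $u_j>0$ in $\Omega_j\cap B_{c_1}$ for large $j$. This determines $\theta$.

It remains to exclude critical points in a smaller ball. Suppose that $\e_j\to0$, $u_j>0$ in $\Omega_j\cap B_{c_1}$, and $\nabla u_j(x_j)=0$ with $\Omega_j\ni x_j\to0$. Rescale by $\dist(x_j,\partial\Omega_j)$ about a boundary point nearest to $x_j$, and normalize $u_j(x_j)=1$. By \eqref{eq.BHP} and Harnack's inequality, the rescaled functions are locally bounded. A limit is a positive harmonic function $v$ in a Lipschitz epigraph which vanishes on the boundary and has an interior critical point.

On the other hand, a positive harmonic function in $\Omega\cap B_r$ vanishing on an $L$-Lipschitz graph through $0$ satisfies $\partial_dv\ge0$ in $\Omega\cap B_{cr}$, with $c=c(d,L)$ \cite[Chapter 11]{CS05}. Letting $r\to\infty$ and using the strong maximum principle, we get $\partial_dv>0$ in the whole epigraph. This is a contradiction.
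\end{proof}

To pass from boundary balls to interior balls, we need to know that a Dirichlet solution cannot be too close to a constant.

\begin{lemma}\label{lem.transfer}
There are a dyadic $R_0\ge32$ and constants $\beta\ge1$, $C,\e>0$ with the following property. Let $u$ be $\e$-admissible in $B_{2R_0}$, let $0\in\Omega$ with $4\le\dist(0,\partial\Omega)<8$, and let $N_u(0,R_0)\le N$. Then
\begin{equation}\label{eq.transfer}
h_{u-t}(y,1)\ge e^{-CN^\beta}\Big(|t|+\sup_{B_{R_0}}|u|\Big)\qquad\text{for all }y\in B_2,\ t\in\R.
\end{equation}
In particular, $N^*_\R(0,1)\le CN^\beta$.
\end{lemma}

\begin{proof}
Normalize $\sup_{B_{R_0}}|u|=1$. The case $|t|\ge2$ is trivial, so assume $|t|<2$. By \eqref{eq.local} and Lemma \ref{lem.mono},
\begin{equation}\label{eq.lowB1}
\sup_{B_1}|u|\ge e^{-C_1N}.
\end{equation}
For $0<s<\frac14$ let $W_s=\{x\in\Omega\cap B_{20}:\dist(x,\partial\Omega)\ge s\}$. Any $x\in W_s$ can be joined to $y$ by going vertically up to a height depending on $L$, then across, and then down. If $R_0=R_0(L)$ is large, this gives a Harnack chain in $\Omega\cap B_{R_0}$ of length at most $C\log(1/s)$. Iterating the interior three-ball inequality along the chain, we obtain $b=b(d,L)>0$ such that
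\[
\sup_{W_s}|u-t|\le C\,h_{u-t}(y,1)^{cs^b}.
\]
Put $s=1/(C_2N)$ and $\beta=1+b$, where $C_2$ is large. Suppose that $h_{u-t}(y,1)\le e^{-C_3N^\beta}$, with $C_3$ large in terms of $C_2$. Then $|u-t|\le\frac14e^{-C_1N}$ in $W_s\supset B_1$. In view of \eqref{eq.lowB1},
\begin{equation}\label{eq.nearconst}
|t|\ge\tfrac34e^{-C_1N}\qquad\text{and}\qquad|u-t|\le\tfrac13|t|\ \text{ in }W_s .
\end{equation}

The function $v=(|u|-2|t|)_+$ is a subsolution in $B_{20}$ and vanishes both in $W_s$ and outside $\Omega$. If $x\in B_{19}$ and $v(x)>0$, then $B_{2s}(x)$ contains a ball of radius $cs$ outside $\Omega$. The weak Harnack inequality gives $v(x)\le(1-c)\sup_{B_{4s}(x)}v$. By iteration, $v\le e^{-c/s}\le|t|$ in $B_{10}$ if $C_2$ is large. Thus $|u|\le3|t|$ in $B_{10}$.

Let $\hat x\in\partial\Omega$ be nearest to $0$, and let $x\in[0,\hat x]$ satisfy $|x-\hat x|=s$. Then $x\in W_s$, while \eqref{eq.local} gives $|u(x)|\le Cs^{\kappa_0}|t|<\frac12|t|$ for large $C_2$. This contradicts \eqref{eq.nearconst} and proves \eqref{eq.transfer}.
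\end{proof}

\section{Estimate of singular sets}\label{sec.est}

Throughout this section, $\theta$ and $c_0$ come from Lemma \ref{lem.bdry}, and $R_0$ and $\beta$ from Lemma \ref{lem.transfer}. Put $r_1=\frac14\min\{c_0,R_0^{-1}\}$. Given $\sigma$, let $\delta$ and $\alpha$ be as in Lemma \ref{lem.drop}.

\subsection{Singular sets of $A$-harmonic functions}

\begin{proposition}\label{prop.local}
For $\sigma\in(0,1)$ there are $C,\e>0$ such that the following holds whenever $u$ is $\e$-admissible in $B_4$, $N\ge2$ and $0<r<1$.

{\rm(i)} If $B_4\subset\Omega$ and $N^*_\R(0,1)\le N$, then $\Sigma(u)\cap B_1$ can be covered by $CN^\alpha r^{-(d-2+\sigma)}$ balls of radius $r$.

{\rm(ii)} If $0\in\partial\Omega$ and $N^*_{\{0\}}(0,1)\le N$, then $\Sigma(u)\cap B_{r_1}$ can be covered by $CN^{\alpha(1+\beta)}r^{-(d-2+2\sigma)}$ balls of radius $r$.
\end{proposition}

\begin{proof}
(i) Let $x\in\Sigma(u)\cap B_1$. Lemma \ref{lem.int}, applied to $u-u(x)$, gives $N_\R(x,s)>\frac32$ for all $s\le1$. So $x\in E_k(1)$ for every $k$, and Proposition \ref{prop.cover} with $\cT=\R$ gives the claim.

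(ii) We may assume that $r\le r_1/4$ is dyadic. For dyadic $\ell\le r_1/4$, put
\begin{align*}
\Sigma_\ell&=\{x\in\Sigma(u)\cap B_{r_1}:\dist(x,\partial\Omega)<8\ell\},\\
\Sigma'_\ell&=\{x\in\Sigma_\ell:\dist(x,\partial\Omega)\ge4\ell\}.
\end{align*}
Let $k\ge0$ be the largest integer with $c_0\delta^k\ge8\ell$. If $x\in\Sigma_\ell$ and $\hat x\in\partial\Omega\cap B_1$ is a nearest boundary point, then $x\in B_{c_0\delta^i}(\hat x)$ for $0\le i\le k$. By Lemma \ref{lem.bdry}, $\hat x\in E_k(1)$, now with $\cT=\{0\}$. Since $\delta^k$ is comparable to $\ell$, Proposition \ref{prop.cover} shows that
\begin{equation}\label{eq.layer}
\Sigma_\ell\ \text{ is covered by }CN^\alpha\ell^{-(d-2+\sigma)}\text{ balls of radius }\ell.
\end{equation}
This takes care of $\Sigma_r$. The rest of $\Sigma(u)\cap B_{r_1}$ lies in the sets $\Sigma'_\ell$ with $r<\ell\le r_1/4$.

Decrease $\e$ so that Lemma \ref{lem.mono} holds with $1+\eta=2^{\sigma/(\alpha\beta)}$. For $x\in\Sigma'_\ell$ we then have $N_u(x,R_0\ell)\le N\ell^{-\sigma/(\alpha\beta)}$, and Lemma \ref{lem.transfer} gives $N^*_\R(x,\ell)\le CN^\beta\ell^{-\sigma/\alpha}$. Applying (i) in $B_{4\ell}(x)\subset\Omega$, we cover $\Sigma(u)\cap B_\ell(x)$ by
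\[
CN^{\alpha\beta}\ell^{-\sigma}(\ell/r)^{d-2+\sigma}
\]
balls of radius $r$. By \eqref{eq.layer}, $CN^\alpha\ell^{-(d-2+\sigma)}$ of the balls $B_\ell(x)$, $x\in\Sigma'_\ell$, suffice to cover $\Sigma'_\ell$. Hence $\Sigma'_\ell$ is covered by $CN^{\alpha(1+\beta)}\ell^{-\sigma}r^{-(d-2+\sigma)}$ balls of radius $r$. Summing over dyadic $\ell>r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\e$ be given by Proposition \ref{prop.local} with $\sigma/2$ in place of $\sigma$. By Fact 2, there are finitely many $\e$-admissible charts, independent of $u$, whose balls $B_{r_1}$ cover $F\cap\Ob$. We include at least one chart centered on $\partial\Omega\cap V$. Normalize $\sup_V|u|=1$.

In one of the charts, $\sup_{B_{r_1}}|u|\ge2^{-N}$. Fix a point $a\in\Omega\cap B_{1/4}$ of this chart, independently of $u$. By \eqref{eq.local}, $h_u(a,1)\ge c2^{-N}$, and so $N_u(a,1)\le CN$. Finitely many applications of Lemma \ref{lem.mono} give $\sup_{B'}|u|\ge e^{-CN}$ on a fixed ball $B'\Subset\Omega\cap V$. By \eqref{eq.chain}, such a bound then holds on all balls of a fixed radius in a fixed compact subset of $\Omega\cap V$. In any chart, each ball $B_1(y)$ with $y\in\Ob\cap B_2$ contains a ball of this kind. Therefore, in every chart,
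\begin{equation}\label{eq.start}
h_u(y,1)\ge e^{-CN}\ \text{ for }y\in\Ob\cap B_2,\qquad N^*_{\{0\}}(0,1)\le CN.
\end{equation}
So Proposition \ref{prop.local}(ii) applies in the boundary charts.

Next, apply Lemma \ref{lem.transfer} at a fixed point and a fixed small scale in a boundary chart. Together with \eqref{eq.start} and Lemma \ref{lem.mono}, it gives a fixed ball $B''\Subset\Omega\cap V$ with
\[
\sup_{B''}|u-t|\ge e^{-CN^\beta}(1+|t|)\qquad\text{for all }t\in\R.
\]
By \eqref{eq.chain} applied to $u-t$, we get $N^*_\R(0,1)\le CN^\beta$ in every interior chart, and Proposition \ref{prop.local}(i) applies there. Altogether, $\Sigma(u)\cap F$ is covered by $CN^{\alpha(1+\beta)}r^{-(d-2+\sigma)}$ balls of radius $r$. This proves \eqref{eq.main} with the exponent $\alpha(1+\beta)$.
\end{proof}

\subsection{Dirichlet eigenfunctions}

\begin{proof}[Proof of Theorem \ref{thm.eigen}]
The domain $\Omega\times\R$ satisfies \eqref{eq.qc} with the same $\omega$. Extend $\varphi_\lambda$ by zero and put $u(x,s)=e^{\sqrt\lambda s}\varphi_\lambda(x)$. This is a Dirichlet solution in $V=\R^d\times(-2,2)$ for the matrix ${\rm diag}(A,1)$. Since $\partial_su=\sqrt\lambda\,u$, we have $\Sigma(u)=S_\lambda\times(-2,2)$. With $F=\Ob\times[-1,1]$,
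\[
\sup_V|u|=e^{\sqrt\lambda}\sup_F|u|.
\]
Theorem \ref{thm.main} in dimension $d+1$ applies with $N=1+2\sqrt\lambda\le C\sqrt\lambda$, and the result follows from Fubini's theorem.
\end{proof}

\subsection{Propagation of smallness}

We show that a set of dimension larger than $d-2$ contains a point at which the doubling index decays geometrically until it is close to $1$.

\begin{lemma}\label{lem.good}
For $\sigma\in(0,1)$ there is $\e>0$ with the following property. Let $u$ be $\e$-admissible in $B_4$, let $N^*_\cT(0,1)\le N$ with $N\ge2$, and let $E\subset\Ob\cap B_1$ satisfy $\cH_\infty^{d-2+3\sigma}(E)\ge m>0$. Then there are $x\in E$ and $r\in(0,1]$ such that
\[
N_\cT(x,r)\le1+\theta\qquad\text{and}\qquad h_{u-t}(x,r)\ge e^{-CN}h_{u-t}(x,1)\quad\text{for all }t\in\cT,
\]
where $C=C(d,L,\sigma,m)$.
\end{lemma}

\begin{proof}
Let $q=\delta^{\sigma/\alpha}<1$. By Proposition \ref{prop.cover}, $E_k(Nq^k)$ is covered by $\delta^{-k(d-2+2\sigma)}$ balls of radius $\delta^k$. Its $(d-2+3\sigma)$-dimensional content is thus at most $C\delta^{k\sigma}$. Hence there are $k_0=k_0(d,L,\sigma,m)$ and a point $x\in E$ which lies in none of these sets with $k\ge k_0$.

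Let $k_*$ be the first $k\ge0$ with $N_\cT(x,\delta^k)\le1+\theta$, or $\infty$ if there is none. For $k_0\le k<k_*$, the choice of $x$ gives $N_\cT(x,\delta^k)<Nq^k$. In particular $k_*<\infty$. Using Lemma \ref{lem.mono} for $k<k_0$ and for the intermediate scales, we find that $N_\cT(x,s)\le CNq^k$ for all $k<k_*$ and all dyadic $s\in[\delta^{k+1},\delta^k]$. The sum of these indices is at most $CN$, so the lemma holds with $r=\delta^{k_*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.small}]
We use Lemma \ref{lem.good} with $\sigma/3$ in place of $\sigma$.

(i) We may assume that $\sup_V|u|=1$ and $\sup_F|u|=2^{1-N}$ with $1\le N<\infty$. Choose charts as in the proof of Theorem \ref{thm.main}, so that \eqref{eq.start} holds. In one of the boundary charts, $E\cap B_1$ has content at least $cm$. Lemma \ref{lem.good} with $\cT=\{0\}$ gives $x\in E$ and $r\le1$ with $N_u(x,r)\le1+\theta$ and $h_u(x,r)\ge e^{-CN}$.

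By Lemma \ref{lem.bdry}, we may assume $u>0$ in $\Omega\cap B_{c_0r}(x)$. Lemma \ref{lem.mono} and the first estimate in \eqref{eq.BHP} give $u(x+c_0c_1re_d)\ge e^{-CN}$. Since $G$ is bounded in the chart, the second estimate in \eqref{eq.BHP} shows that $u/G\ge e^{-CN}$ in $\Omega$ near $x$. As $\sup_F|u|=2^{1-N}$, this is the desired inequality.

(ii) We may assume that $\sup_{B_1}|\nabla u|=1$ and $\sup_{B_{1/2}}|\nabla u|=2^{1-N}$ with $1\le N<\infty$. For every $t\in\R$, the gradient estimate gives $\sup_{B_{3/4}}|u-t|\ge c2^{-N}$, and hence
\[
\sup_{B_1}|u-t|\le\sup_{B_{3/4}}|u-t|+1\le C2^N\sup_{B_{3/4}}|u-t|.
\]
Cover $\overline{B_{1/2}}$ by the unit balls of finitely many interior charts. By \eqref{eq.chain}, in each chart $N^*_\R(0,1)\le CN$, and $h_{u-t}(y,1)\ge e^{-CN}$ for all $y\in B_2$ and $t\in\R$. Apply Lemma \ref{lem.good} with $\cT=\R$ in a chart where $E\cap B_1$ has content at least $cm$, and take $t=u(x)$. We obtain $x\in E$ and $r\le1$ with
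\[
N_{u-u(x)}(x,r)\le\tfrac32\qquad\text{and}\qquad h_{u-u(x)}(x,r)\ge e^{-CN}.
\]
Lemma \ref{lem.int} now gives $|\nabla u(x)|\ge e^{-CN}$, which proves (ii).
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop.carleman}}\label{app}

Put $v=e^{-\tau\Phi}w$, $X=A\nabla\Phi$ and $q=X\cdot\nabla\Phi$. In $\Omega$ we have
\begin{equation}\label{eq.conj}
f:=-e^{-\tau\Phi}\cL w=\nabla\cdot A\nabla v+\tau^2qv+\tau\big(2X\cdot\nabla v+(\nabla\cdot X)v\big).
\end{equation}
In particular, $\nabla\cdot A\nabla v\in L^2(\Omega)$. All integrals below are over $\Omega$, and the constants depend only on $\Phi$ and $U$.

We first prove the Rellich inequality
\begin{equation}\label{eq.rellich}
2\int(\nabla\cdot A\nabla v)\,X\cdot\nabla v\ge\int\Big(\Delta\Phi\,|\nabla v|^2-2\nabla^2\Phi\,\nabla v\cdot\nabla v-C\gamma_0|\nabla v|^2\Big).
\end{equation}
A one-sided domain variation avoids any use of boundary regularity. For small $s>0$ let $v_s(x)=v(x+sX(x))$. The hypothesis $n\cdot X\ge\kappa$ and the continuity of $X$ show that the function $x_d-\phi(x')$ is nonincreasing along the segment from $x$ to $x+sX(x)$, whenever $x$ is close to $\partial\Omega\cap\supp v$. It follows that $v_s$ vanishes outside $\Omega$, so $v_s\in H_0^1(\Omega)$. Since $A$ is symmetric and positive,
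\[
-2\int(\nabla\cdot A\nabla v)(v_s-v)=2\int A\nabla v\cdot\nabla(v_s-v)\le\int A\nabla v_s\cdot\nabla v_s-\int A\nabla v\cdot\nabla v.
\]
Make the bi-Lipschitz change of variables $y=x+sX(x)$. We have $\nabla X(x)=\nabla^2\Phi(y)+O(\gamma_0+s)$ and $A(x)=A(y)+O(\gamma_0s)$. The right side is therefore at most
\[
s\int\Big(2\nabla^2\Phi\,\nabla v\cdot\nabla v-\Delta\Phi\,|\nabla v|^2+C(\gamma_0+s)|\nabla v|^2\Big).
\]
As $s\to0$, $(v_s-v)/s\to X\cdot\nabla v$ in $L^2$, and \eqref{eq.rellich} follows.

Now define the smooth function $\zeta=\Delta\Phi+g''-g'/\rho$, and multiply \eqref{eq.conj} by $Pv=2X\cdot\nabla v+\zeta v$. Besides \eqref{eq.rellich}, the terms which appear satisfy
\begin{align*}
\int(\nabla\cdot A\nabla v)\,\zeta v&\ge-\int\Big(\zeta|\nabla v|^2+C\gamma_0|\nabla v|^2+C|v||\nabla v|\Big),\\
\tau^2\int qv\,Pv&=\tau^2\int\big(\zeta q-\nabla\cdot(qX)\big)v^2\\
&\ge\tau^2\int\Big((\zeta-\Delta\Phi-2g'')(g')^2-C\gamma_0\Big)v^2,\\
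\tau\int\big(2X\cdot\nabla v+(\nabla\cdot X)v\big)Pv&\ge\frac\tau2\int(Pv)^2-C\tau\int v^2 .
\end{align*}
The eigenvalues of $\nabla^2\Phi$ are $g''$ and $g'/\rho$, and the latter is the larger. Let $\xi=-g''-g'/\rho$, which is bounded below by a positive constant on $\overline U$ by \eqref{eq.barrier}. Our choice of $\zeta$ gives
\[
\Delta\Phi-\zeta-2g'/\rho=\xi=\zeta-\Delta\Phi-2g''.
\]
Adding the four inequalities, we obtain
\begin{align*}
\int fPv\ge{}&\int\xi\big(|\nabla v|^2+\tau^2(g')^2v^2\big)+\frac\tau2\int(Pv)^2\\
&-C(\gamma_0+\tau^{-1})\int\big(|\nabla v|^2+\tau^2v^2\big).
\end{align*}
The left side is at most $\frac1{2\tau}\int f^2+\frac\tau2\int(Pv)^2$. For $\gamma_0$ small and $\tau$ large, we conclude that $\tau^3\int v^2\le C\int f^2$. \qed

\end{document}
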